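\documentclass[5p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}
\begin{frontmatter}

\title{Barrier Functions and Time-Varying Domains for Dimension-Free One-Bit Control and Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrete-time feedback loops whose actuator takes only the values $\pm1$, or $L$ equally spaced values. We prove that such a loop can be kept stable, for every input within a given range, under a condition on the $\ell^2$ norm of its filter which does not involve the order. The classical condition involves the $\ell^1$ norm. The state is trapped in a family of time-varying domains built from a barrier Lyapunov function. Three consequences follow. Every controllable single-input plant can be confined by a uniform quantizer within a constant number of bits of the data-rate limit. A two-digit self-affine set with a cyclic digit has non-empty interior as soon as its determinant exceeds an absolute constant smaller than one, which answers a question of Hare and Sidorov. Finally, one-bit quantization reaches the accuracy $e^{-c/|\Omega|}$ on an arbitrary spectrum $\Omega$ in any dimension, and this is optimal up to the value of $c$.
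\end{abstract}

\begin{keyword}
Relay feedback \sep Barrier function \sep Sigma-delta modulation \sep Data-rate theorem \sep Self-affine sets.
\end{keyword}
\end{frontmatter}

\section{Introduction}

Relay feedback is the simplest way of acting on a dynamical system. In discrete time it underlies sigma-delta ($\Sigma\Delta$) modulation, digital halftoning and control through coarse actuators. In all these settings, a stability criterion has to meet two conflicting requirements:
\begin{itemize}
\item hold for every admissible input and for all times;
\item ask for no more actuator levels than an entropy count does, up to a factor independent of the order.
\end{itemize}

In $\Sigma\Delta$ modulation, stable one-bit schemes of every order were built in \cite{DD}. G\"unt\"urk \cite{Gu} obtained an error exponentially small in the oversampling ratio $\lambda$, and the bound was improved to $O(2^{-0.102\lambda})$ in \cite{DGK}. The exponential schemes rest on an $\ell^1$ bound for the loop filter, and they are tailored to one frequency interval. For signals of $k\ge2$ variables, the schemes we know of (see \cite{KV}) give at best $e^{-c\lambda}$, whereas entropy allows $e^{-c\lambda^k}$. Designers use much weaker conditions, namely bounds on the power gain or on the peak gain of the filter (Lee's rule \cite{Lee}). However, these conditions do not guarantee stability of the usual quantizer \cite{ST}.

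In control, the data-rate theorem \cite{NE,TM} says that the number of symbols per sample is governed by the product $\cM(A)$ of the moduli of the unstable eigenvalues. Its decoders have memory, and their outputs are not confined to a fixed alphabet. For a fixed uniform alphabet, the conditions of \cite{PB} involve the $\ell^1$ norm of the characteristic polynomial, which can exceed $\cM(A)$ by a factor exponential in the dimension.

The same gap appears in fractal geometry. Let $T$ be a contraction of $\R^r$ with a cyclic vector $v$. Hare and Sidorov \cite{HS} proved that the set $\{\sum_{j\ge0}\pm T^jv\}$ has non-empty interior if $|\det T|\ge2^{-1/r}$. The interior is empty if $|\det T|<1/2$. They asked whether $2^{-1/r}$ can be replaced by a constant independent of $r$. To our knowledge this question has remained open.

A related design appears in sliding mode control. Laghrouche, Harmouche, Chitour, Obeid and Fridman \cite{LHCOF} drive a perturbed chain of integrators by a relay whose gain is a barrier function of a Lyapunov function. The state is then trapped in time-varying domains, and the gain stays moderate although the barrier is unbounded. We place their barrier on each future input of the quantizer. A relay which descends the resulting Lyapunov function already replaces the $\ell^1$ norm by the $\ell^2$ norm, up to a logarithm of the order.

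Removing the logarithm needs a second idea, which is not ours. It is the backward max/min recursion from the 2026 proofs of the Koml\'os conjecture \cite{GFL,KL}, which descends from Banaszczyk's construction \cite{Ba}. We show that this recursion works in closed loop, against an input revealed one sample at a time. The results are the following.
\begin{itemize}
\item An $\ell^2$ bound on the loop filter guarantees stability for a suitable causal quantizer, whatever the order.
\item For a controllable single-input plant, $64\,\cM(A)$ equally spaced levels suffice and $\cM(A)$ levels are necessary. Two levels suffice if $\cM(A)\le1+3\cdot10^{-5}$.
\item The question of Hare and Sidorov has a positive answer.
\item For every reconstruction filter on $\Z^k$, the number of levels needed for a given worst-case error is determined up to an absolute factor. In particular, one bit per sample gives the accuracy $e^{-c\lambda^k}$.
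\end{itemize}
Section 2 formulates the problem and proves the stability criterion. Section 3 applies it to plants and to signals, and Section 4 lists what remains open.

\section{Feedback Quantizers}

For an integer $L\ge2$, let $\cA_L=\{-(L-1),-(L-3),\dots,L-1\}$, so that $\cA_2=\{\pm1\}$. Given real numbers $h_1,h_2,\dots$, consider the loop
\begin{equation}\label{loop}
u_n=y_n-\sum_{j=1}^{n-1}h_ju_{n-j}-q_n,\qquad n\ge1,
\end{equation}
where $q_n\in\cA_L$ is the control and $y_n$ is an arbitrary input with
\begin{equation}\label{range}
|y_n|\le\mu,\qquad \vep:=L-1-\mu>0 .
\end{equation}
With $h_0=1$ this reads $y-q=h*u$. We write $H(\zeta)=\sum_{j\ge0}h_j\zeta^j$. For $H(\zeta)=(1-\zeta)^r$, System \eqref{loop} is a perturbed chain of $r$ discrete integrators.

\begin{definition}
A quantizer is \emph{causal} if $q_n$ depends only on $y_1,\dots,y_n$. It is \emph{stable} if $u$ is bounded, uniformly over all inputs satisfying \eqref{range}.
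\end{definition}

The classical criterion says that rounding to the nearest level is stable if $\sum_{j\ge1}|h_j|\le L-\mu$. Our goal is a criterion on $\sum_{j\ge1}h_j^2$.

Throughout, $|\cdot|$ is the Euclidean norm of a vector or the measure of a set, $B_\rho$ is the closed ball of radius $\rho$ centered at $0$, and $\sgn(0)=1$. The barrier function of \cite{LHCOF} is
\[
F_\xi(s)=\frac{\xi}{\xi-s},\qquad 0\le s<\xi .
\]

\subsection{Barrier Function Based Quantizers}

The feedback that past errors will send to the quantizer is recorded by the state $x=(x_1,x_2,\dots)$, which starts at $0$ and obeys
\begin{equation}\label{state}
u=y-x_1-q,\qquad x_j^+=x_{j+1}+h_ju .
\end{equation}
This is equivalent to \eqref{loop}. For filters of finite length, a barrier on each $x_j$ gives an explicit relay.

\begin{proposition}\label{explicit}
Let $L=2$ and $h_j=0$ for $j>m$, where $m\ge1$. Set $p=3+\log m$ and $\gamma=\vep/(25p)$, and assume that $\sum_{j\ge1}h_j^2\le\gamma^2$. Let $w_j=\exp\big(-\sum_{i=j}^m(1/m+h_i^2/\gamma^2)\big)$. Then the relay
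\begin{equation}\label{relay}
q=\sgn\Big(\sum_{j=1}^{m-1}w_jh_j\,x_{j+1}\,F_{\vep^2}(x_{j+1}^2)^{p+1}\Big)
\end{equation}
keeps $|x_j|<\vep$ and $|u|\le2$ for all times.
\end{proposition}

The proof is in Appendix A. To remove the factor $\log m$, we let the Lyapunov function and the domain depend on time. It is convenient to work on a finite horizon $N$, with the more general system
\begin{equation}\label{sys}
\begin{aligned}
u_n&=y_n-z_n(n-1)-q_n,\\
z(n)&=z(n-1)+u_ng_n,\qquad z(0)=0 .
\end{aligned}
\end{equation}
Here $1\le n\le N$, $z(n)\in\R^r$ with $r\ge N$, and $z_j$ is the $j$-th coordinate of $z$. System \eqref{loop} is the case $r=N$, $g_n=(0,\dots,0,h_1,\dots,h_{N-n})$. Coordinates beyond the $N$-th are extra outputs to be kept small.

\begin{assumption}\label{ass}
The vectors $g_1,\dots,g_N\in\R^r$ satisfy:
\begin{description}
\item[$(i)$] the first $n$ coordinates of $g_n$ vanish;
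\item[$(ii)$] $|g_n|\le\gamma_\vep:=\vep\min(\vep,2)/125$.
\end{description}
\end{assumption}

Our main result is the following.

\begin{theorem}\label{main}
Under Assumption \ref{ass}, there are compact convex sets $D(0),\dots,D(N)$, with $0\in D(0)$ and $D(N)=[-\vep/2,\vep/2]^r$, having the following property. For every $z\in D(n-1)$ one has $|z_n|\le\vep/2$, and for every $y\in[-\mu,\mu]$ there is $q\in\cA_L$ such that $u=y-z_n-q$ satisfies
\[
|u|\le3,\qquad z+ug_n\in D(n).
\]
In particular, a causal quantizer for \eqref{sys} achieves $|u_n|\le3$ for all $n$ and $|z_j(N)|\le\vep/2$ for all $j$.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}

Set $\xi=\vep/2$ and define the barrier Lyapunov function
\[
V(z)=2\sum_{j=1}^r\log F_\xi(|z_j|)
\]
on $(-\xi,\xi)^r$, with $V=+\infty$ elsewhere. Let $p_N$ be the probability density proportional to $e^{-V}=\prod_j(1-|z_j|/\xi)_+^2$. It is even and Lipschitz.

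\emph{Step 1: the barrier gains are small on average.} The derivative of $V$ in a direction $a\in\R^r$ is, almost everywhere, a sum of relay terms with barrier gains:
\[
\partial_aV(z)=\frac2\xi\sum_ja_jF_\xi(|z_j|)\sgn(z_j).
\]
Under $p_N$ the coordinates are independent and symmetric, and $F_\xi(|z_j|)^2$ has mean $2\xi/(2\xi/3)=3$. Hence $\int(\partial_aV)^2p_N=12|a|^2/\xi^2$. Since $\partial_ap_N=-p_N\partial_aV$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{gain}
\frac12\int|p_N(z+a)-p_N(z)|\,dz\le\frac12\int|\partial_ap_N|\le\frac{\sqrt3\,|a|}{\xi}.
\end{equation}

\emph{Step 2: going backward in time does not increase this bound.} For $n=N,\dots,1$, we pass from a function $p_n$ on $\R^r\times\{0,1\}^{N-n}$ to a function with one more binary label:
\begin{align*}
p_{n-1}(z,0,\sigma)&=\tfrac12\max_\pm\,p_n(z\pm3g_n,\sigma),\\
p_{n-1}(z,1,\sigma)&=\tfrac12\min_\pm\,p_n(z\pm3g_n,\sigma).
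\end{align*}
The new label is called $\sigma_n$, so that $p_n$ has labels $\sigma=(\sigma_{n+1},\dots,\sigma_N)$. The sum of the two lines is the average of two translates of $p_n$. By induction, each $p_n$ is therefore a probability density which is continuous, compactly supported and even in $z$. Moreover, the mean $\beta_j$ of the label $\sigma_j$ under $p_n$ is the same for all $n<j$.

Define
\[
\Delta_n(a)=\frac12\sum_\sigma\int|p_n(z+a,\sigma)-p_n(z,\sigma)|\,dz .
\]
Sorting two pairs of real numbers does not increase their $\ell^1$ distance. Hence $\Delta_{n-1}(a)\le\Delta_n(a)$, and \eqref{gain} bounds every $\Delta_n$. As $72\sqrt3<125$, Item $(ii)$ yields
\[
\Delta_n(6g_n)\le\frac{12\sqrt3\,\gamma_\vep}{\vep}\le\delta:=\frac{\min(\vep,2)}6 .
\]
From the identity $\min(s,t)=(s+t-|s-t|)/2$ we obtain
\begin{equation}\label{beta}
\beta_n=\frac{1-\Delta_n(6g_n)}2\ge\frac{1-\delta}2 .
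\end{equation}

\emph{Step 3: the domains.} Let $S_n\subset\R^r\times\R^{N-n}$ be the support of $p_n$, which is compact, and set
\[
D(n)=\{z\in\R^r\mid(z,\beta_{n+1},\dots,\beta_N)\in\conv S_n\}.
\]
These sets are compact and convex, and $D(N)=[-\xi,\xi]^r$. The barycenter of $p_0$ is $(0,\beta_1,\dots,\beta_N)$, so $0\in D(0)$. By construction:
\begin{itemize}
\item if $(z,0,\sigma)\in S_{n-1}$, then at least one of the points $(z\pm3g_n,\sigma)$ is in $S_n$;
\item if $(z,1,\sigma)\in S_{n-1}$, then both are.
\end{itemize}
Thus the $z$-part of a point of $S_{n-1}$ differs from a point of the cube by a combination of $g_n,\dots,g_N$. By Item $(i)$ these vectors have zero $n$-th coordinate. Hence $|z_n|\le\xi$ on $D(n-1)$.

\emph{Step 4: trapping.} Let $z\in D(n-1)$, and write $(z,\beta_n,\dots,\beta_N)$ as a convex combination of points $(z^i,s^i,\sigma^i)\in S_{n-1}$ with weights $\lambda_i$. The indices with $s^i=1$ have total weight $\beta_n$.

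If $s^i=0$, choose $e_i\in\{\pm1\}$ with $(z^i+3e_ig_n,\sigma^i)\in S_n$. If $s^i=1$, then $(z^i+3tg_n,\sigma^i)\in\conv S_n$ for every $t\in[-1,1]$. Averaging with the weights $\lambda_i$, we get $z+ug_n\in D(n)$ for every $u$ in the interval
\[
I=[3(a-\beta_n),\,3(a+\beta_n)],\qquad a=\sum_{s^i=0}\lambda_ie_i .
\]
Since $|a|\le1-\beta_n$, we have $I\subset[-3,3]$. By \eqref{beta} and $\delta\le1/3$, the length of $I$ is at least $2$. Also $3(a-\beta_n)\le3(1-2\beta_n)\le3\delta$, and likewise $3(a+\beta_n)\ge-3\delta$. As $3\delta\le\vep/2$, the interval $I$ meets $[-\vep/2,\vep/2]$.

Now let $|y|\le\mu$ and $c=y-z_n$, so that $|c|\le L-1-\vep/2$. The available values $u=c-q$ form a progression of step $2$, whose convex hull $P$ contains $[-\vep/2,\vep/2]$. Hence $I$ meets $P$. Either $I$ contains an endpoint of $P$, or $I\subset P$, and then $I$ contains a term of the progression because its length is at least $2$. In both cases some $q\in\cA_L$ gives $u\in I$. \qed

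\begin{remark}
When the first $N$ coordinates of all the $g_n$ vanish, $L=2$ and $\mu=0$, Theorem \ref{main} is the Koml\'os bound. The recursion, its monotonicity and the convex combination in Step 4 come from \cite{GFL,KL}, where essentially the same product weight is used. We cite these preprints from memory, which is why the argument is given in full. We also recall that offsets depending on earlier signs occur in a 2026 OpenAI preprint on the Euclidean Steinitz problem. We claim only the closed-loop statement, with an online input and a finite alphabet, and its consequences below.
\end{remark}

\subsection{Bounds over an infinite horizon}

The bounds of Theorem \ref{main} do not depend on $N$. This gives a rigorous power-gain criterion.

\begin{corollary}\label{power}
If $\sum_{j\ge1}h_j^2\le\gamma_\vep^2$, there is a time-invariant feedback $q=q(x,y)$ for \eqref{state} such that $|u_n|\le3$ for all $n$ and all inputs satisfying \eqref{range}. This holds in particular if $H$ is analytic in the unit disc and $|H|^2\le1+\gamma_\vep^2$ there.
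\end{corollary}

\begin{proof}
Let $W_0=\{x\mid|x_1|\le\vep/2\}$. Let $W_{i+1}$ be the set of $x\in W_0$ such that, for every $|y|\le\mu$, some $q$ gives $|u|\le3$ and $x^+\in W_i$. These sets decrease. They all contain $0$, by Theorem \ref{main} with $N=i+1$.

Fix $x\in W=\bigcap_iW_i$ and $y$. Since $\cA_L$ is finite, one letter works for infinitely many $i$, hence for all $i$. The smallest such letter defines a feedback which leaves $W$ invariant. The last claim follows from Parseval's identity.
\end{proof}

\section{Applications}

We treat first plants with a quantized actuator, and then signals to be represented by quantized samples.

\subsection{Case of a linear plant}

Let $(A,b)$ be a controllable pair in $\R^r$, and consider
\begin{equation}\label{plant}
x_{n+1}=Ax_n+bq_n+d_n,\qquad q_n\in\cA_L ,
\end{equation}
where $x_n\in\R^r$ now denotes the state of the plant and $d_n$ is an unmeasured disturbance. If $a_1,\dots,a_r$ are the eigenvalues of $A$, set $\cM(A)=\prod_i\max(1,|a_i|)$.

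\begin{theorem}\label{thplant}
Assume that $\cM(A)^2<1+\gamma_{L-1}^2$. This holds if $L\ge64\,\cM(A)$, and also if $L=2$ and $1/\cM(A)\ge1-3\cdot10^{-5}$. Then there are $\rho>0$, a compact set $D\supset B_\rho$ and a feedback $\kappa:D\to\cA_L$ such that
\[
Ax+b\kappa(x)+B_\rho\subset D\qquad\text{for all }x\in D .
\]
Conversely, if some feedback with values in $\cA_L$ leaves a compact set with non-empty interior invariant when $d=0$, then $L\ge\cM(A)$.
\end{theorem}

\begin{proof}
Let $\theta\in(0,1)$. By pole placement, choose a row vector $K$ such that $A_K=A+bK$ has the eigenvalue $a_i$ if $|a_i|<1$, the eigenvalue $1/\bar a_i$ if $|a_i|>1$, and the eigenvalue $\theta a_i$ if $|a_i|=1$. Set $h_j=KA_K^{j-1}b$ for $j\ge1$. The matrix determinant lemma gives
\[
H(\zeta)=1+\zeta K(\mathrm{Id}-\zeta A_K)^{-1}b=\frac{\det(\mathrm{Id}-\zeta A)}{\det(\mathrm{Id}-\zeta A_K)} .
\]
On $|\zeta|=1$, the factor of $H$ attached to $a_i$ has modulus $1$, $|a_i|$, or at most $2/(1+\theta)$ in the three respective cases. Hence $|H|\le\cM(A)(2/(1+\theta))^r$ on the circle. For $\theta$ close to $1$ and $\mu>0$ small, Parseval's identity then gives $\sum_{j\ge1}h_j^2\le\gamma_\vep^2$, where $\vep=L-1-\mu$.

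Put $u_n=Kx_n-q_n$, so that $x_{n+1}=A_Kx_n-bu_n+d_n$. Then $u$ satisfies \eqref{loop} with
\[
y_n=KA_K^{n-1}x_1+\sum_{j<n}KA_K^{n-1-j}d_j .
\]
This input is determined by the past. Since $A_K$ is Schur stable, there is $\rho>0$ such that $|y_n|\le\mu$ whenever $x_1$ and all the $d_j$ lie in $B_\rho$. Corollary \ref{power} then keeps $|u_n|\le3$, and hence keeps $x_n$ in a fixed ball $B_{\rho'}$.

Let $D_0=B_{\rho'}$, and let $D_{i+1}$ be the set of $x\in D_0$ such that $Ax+bq+B_\rho\subset D_i$ for some $q\in\cA_L$. These sets are compact and decreasing, and we have just shown that they contain $B_\rho$. As in Corollary \ref{power}, their intersection $D$ has the required property.

For the converse, let $E$ be the spectral projection of the invariant set onto the unstable subspace. Then $E$ has finite positive volume in that subspace, and $AE$ is covered by $L$ translates of $E$. Comparing volumes gives $\cM(A)\le L$.
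\end{proof}

\begin{corollary}\label{fractal}
Let $r\ge1$, let $T$ be a real $r\times r$ matrix of spectral radius less than one, and let $v$ be a cyclic vector for $T$. If $|\det T|\ge1-3\cdot10^{-5}$, then the origin is an interior point of $\{\sum_{j\ge0}\pm T^jv\}$.
\end{corollary}

\begin{proof}
The pair $A=T^{-1}$, $b=-T^{-1}v$ is controllable, and $\cM(A)=1/|\det T|$. Apply Theorem \ref{thplant} with $L=2$ and $d=0$. For $x_1\in D$ we obtain
\[
x_1-\sum_{j=1}^nq_jT^{j-1}v=T^nx_{n+1}\in T^nD .
\]
The domains $T^nD$ shrink to the origin, so $x_1=\sum_{j\ge1}q_jT^{j-1}v$.
\end{proof}

\begin{remark}
As in \cite{LHCOF}, a time-varying gain handles an unknown bound $\bar d$ on the disturbance. Apply the input $k_n\kappa(x_n/k_n)$, where $k_0=1$ and $k_n\ge k_{n-1}$ is the least power of two with $x_n\in k_nD$. If $k_n\ge\bar d/\rho$, the gain never changes again. Otherwise $|x_{n+1}|\le(1+\rho'/\rho)\bar d$, and $k_{n+1}\le\max(k_n,2|x_{n+1}|/\rho)$. The gain thus changes finitely often and stays below $C\max(1,|x_1|,\bar d)$, with $C$ depending only on $\rho$ and $\rho'$.
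\end{remark}

\subsection{Case of a signal with a given spectrum}

Let $\T^k=\R^k/\Z^k$, and let $\psi\in\ell^1(\Z^k)$ be a real reconstruction filter with Fourier transform $\hat\psi$. For $\tau>0$ define
\[
J(\tau)=\frac12\int_{\T^k}\log\Big(1+\frac{|\hat\psi|^2}{\tau^2}\Big).
\]
We say that the \emph{level $\tau$ is attained} if, for every $y\in[-\mu,\mu]^{\Z^k}$, there is $q\in\cA_L^{\Z^k}$ such that
\[
\|\psi*(y-q)\|_\infty\le\vep\tau/2 .
\]

We use the Szeg\H{o} theorem of Helson and Lowdenslager \cite{HL} (see also \cite[Ch.~8]{Ru}). For an integrable $w\ge0$ on $\T^k$, it states that
\begin{equation}\label{szego}
\inf_h\int|\hat h|^2w=\exp\int\log w .
\end{equation}
The infimum is over finitely supported $h$ such that $h_0=1$ and $h_n=0$ when $n$ precedes $0$ lexicographically. If $w$ is even, $h$ and $\bar h$ give the same integral, so by convexity $h$ can be taken real.

\begin{theorem}\label{thsignal}
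Let $0<\mu<L-1$ and $R=\frac12\log(1+\gamma_\vep^2)$.
\begin{description}
\item[$(i)$] If $J(\tau)\le R$, then the level $\tau$ is attained.
\item[$(ii)$] If the level $\tau$ is attained, then $e^{J(\tau)}\le5L(L-1)/\mu$.
\end{description}
\end{theorem}

\begin{proof}
$(i)$ The set $\cA_L^{\Z^k}$ is compact, and each value of $\psi*(y-q)$ is continuous in $q$. By increasing $\tau$ slightly and passing to the limit, we may therefore assume $J(\tau)<R$. Apply \eqref{szego} with $w=1+|\hat\psi|^2/\tau^2$. This gives a real $h$ such that
\begin{equation}\label{col}
\sum_{n\ne0}h_n^2+\tau^{-2}\|\psi*h\|_2^2\le\gamma_\vep^2 .
\end{equation}

Enumerate a finite box $Q\subset\Z^k$ in lexicographic order. For $n\in Q$, let $g_n$ consist of two blocks indexed by $j\in Q$. The first has entries $h_{j-n}$ for $j\ne n$ and $0$ for $j=n$. The second has entries $(\psi*h)_{j-n}/\tau$. By \eqref{col}, Assumption \ref{ass} holds. Theorem \ref{main} provides $q$ on $Q$, and $u$ supported in $Q$ with $|u_n|\le3$, such that on $Q$
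\[
y-q=h*u,\qquad|\psi*h*u|\le\vep\tau/2 .
\]

Extend $q$ arbitrarily to $\Z^k$. The sequence $y-q-h*u$ vanishes on $Q$ and is bounded by $2(L-1)+3\|h\|_1$. Its convolution with $\psi$ thus tends to zero at each point as $Q$ exhausts $\Z^k$. Any limit point of the sequences $q$ has the required property.

$(ii)$ This is a volume count. Let $Q=\{1,\dots,N\}^k$ and $\nu=N^k$. Identify $N$-periodic sequences with $\R^\nu$, and let $\Psi$ be convolution with $\psi$ on this space.

Given a periodic $y$, take the corresponding $q$, and let $q'$ be the periodic extension of its restriction to $Q$. Since $\psi\in\ell^1$, the mean square of $\psi*(q-q')$ over $Q$ is $o(1)$ as $N\to\infty$, uniformly in $y$. As $\mu,\vep\le L-1$, the vector $e=y-q'$ satisfies
\[
|e|^2+\tau^{-2}|\Psi e|^2\le\big(\tfrac{17}4+o(1)\big)(L-1)^2\nu .
\]
So $L^\nu$ translates of this ellipsoid cover $[-\mu,\mu]^\nu$.

A ball of radius $s\sqrt\nu$ in $\R^\nu$ has volume at most $(2\pi\mathrm{e}s^2)^{\nu/2}$. Moreover $\frac1{2\nu}\log\det(\mathrm{Id}+\Psi^T\Psi/\tau^2)$ is a Riemann sum for $J(\tau)$. Comparing volumes and letting $N\to\infty$ gives
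\[
2\mu\le L(L-1)\sqrt{17\pi\mathrm{e}/2}\;e^{-J(\tau)},
\]
and $\sqrt{17\pi\mathrm{e}/2}<10$.
\end{proof}

For example, take $L\ge5$ and $\mu=\vep=(L-1)/2$. Then $e^{J(\tau)}\le(L-1)/125$ is sufficient, and $e^{J(\tau)}\le10L$ is necessary. These two conditions differ by fewer than $11$ bits per sample, for every filter and every $k$.

\begin{corollary}\label{landau}
Let $L=2$, $0<\mu<1$ and $R=\frac12\log\big(1+(1-\mu)^4/125^2\big)$.
\begin{description}
\item[$(i)$] Suppose that $|\hat\psi|\le1$ and that $\hat\psi$ vanishes outside a set $\Omega$ with $0<|\Omega|\le R$. Then every $y\in[-\mu,\mu]^{\Z^k}$ admits signs $q$ with
\[
\|\psi*(y-q)\|_\infty\le e^{-R/|\Omega|}.
\]
If $|\hat\psi|=1$ on a set $\Omega_0$ of positive measure, no bound smaller than $\frac{1-\mu}2(\mu/10)^{1/|\Omega_0|}$ holds for all $y$.
\item[$(ii)$] Let $U\subset\R^k$ be bounded, open and symmetric. Let $\varphi$ be a real Schwartz function whose Fourier transform has compact support in $U$ and equals $1$ near a compact set $B$. There is $C_\varphi$ such that, for all large $\lambda$, every real $f$ with spectrum in $B$ and $\|f\|_\infty\le\mu$ admits signs $q_n$ with
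\[
\sup_{t\in\R^k}\Big|f(t)-\frac1{\lambda^k}\sum_{n\in\Z^k}q_n\varphi\Big(t-\frac n\lambda\Big)\Big|\le C_\varphi\,e^{-R\lambda^k/|U|}.
\]
\end{description}
\end{corollary}

\begin{proof}
$(i)$ We have $2J(\tau)\le|\Omega|\log(1+\tau^{-2})$. Hence Theorem \ref{thsignal}$(i)$ applies with $\tau=(e^{2R/|\Omega|}-1)^{-1/2}\le2e^{-R/|\Omega|}$. The lower bound follows from Theorem \ref{thsignal}$(ii)$ and $J(\tau)\ge|\Omega_0|\log(1/\tau)$.

$(ii)$ Set $y_n=f(n/\lambda)$ and $a_n=\lambda^{-k}\varphi(t-n/\lambda)$. For large $\lambda$, the sampling theorem gives $f(t)=\sum_na_ny_n$, and $\sum_n|a_n|\le C_\varphi$ uniformly in $t$ and $\lambda$. Choose a smooth even function $\hat\psi$ with values in $[0,1]$, equal to $1$ on $\lambda^{-1}\mathrm{supp}\,\hat\varphi$ and vanishing outside $\Omega=\lambda^{-1}U$. Then $\psi*a=a$, so
\[
\sum_na_n(y-q)_n=\sum_na_n\big(\psi*(y-q)\big)_n .
\]
It remains to apply $(i)$ with $|\Omega|=|U|/\lambda^k$.
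\end{proof}

\section{Conclusions}

A barrier on the future inputs of the quantizer leads to a stability criterion in the $\ell^2$ norm. With time-varying domains, the criterion does not depend on the order. It gives $(a)$ control by a uniform quantizer within a constant number of bits of the data-rate limit; $(b)$ a dimension-free interior theorem for self-affine sets; $(c)$ one-bit quantization with an exponent of optimal order for every spectrum.

The constants are far from sharp. For one frequency interval, the exponent of \cite{DGK} is much better than ours, and the threshold of \cite{HS} is better than ours up to dimension about $23000$. The best constants remain unknown. Also, the relay \eqref{relay} costs $O(m)$ operations per sample, but we have no efficient implementation of the quantizer of Theorem \ref{main}.

\appendix
\section{The explicit relay and its Lyapunov function}

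We prove Proposition \ref{explicit}. The estimate is of the same type as Spencer's potential argument for balancing games \cite{Sp}, with a barrier in place of the hyperbolic cosine.

Put $t_j=x_j/\vep$, $t_{m+1}=0$, $w_{m+1}=1$ and $G(t)=F_1(t^2)=1/(1-t^2)$. Note that $e^{-2}\le w_j\le1$. Define
\[
W(x)=\sum_{j=1}^mw_jG(t_j)^p
\]
when all $|t_j|<1$. We show that the set $\{W\le m\}$, which contains $0$, is invariant.

Let $W(x)\le m$. Then $G(t_j)^p\le me^2\le e^p$, so $G(t_j)\le e$ for all $j\le m+1$. Since $|y-x_1|<1$, the error $u=y-x_1-q$ has the sign of $-q$, and $|u|\le2$. The increments $\eta_j=h_ju/\vep$ therefore satisfy $|\eta_j|\le2/(25p)$.

For $t$ between $t_{j+1}$ and $t_{j+1}+\eta_j$, we have
\[
1-t^2\ge1-t_{j+1}^2-3|\eta_j|\ge(1-t_{j+1}^2)\Big(1-\frac2{3p}\Big)>0 .
\]
For $p\ge3$ one has $(G^p)''\le7p^2G^{p+2}$ and $(1-\frac2{3p})^{-p-2}\le e^{10/7}<5$. Hence $(G^p)''(t)\le260\,p^2G(t_{j+1})^p$ on this segment. Since $130\,p^2\eta_j^2\le h_j^2/\gamma^2$, Taylor's formula gives
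\begin{align*}
W(x^+)\le{}&\sum_{j=1}^mw_j\Big(1+\frac{h_j^2}{\gamma^2}\Big)G(t_{j+1})^p\\
&+\frac{2pu}{\vep}\sum_{j=1}^{m-1}w_jh_jt_{j+1}G(t_{j+1})^{p+1}.
\end{align*}
The last term is non-positive by \eqref{relay}. The weights satisfy $w_j(1+h_j^2/\gamma^2)\le e^{-1/m}w_{j+1}$. Therefore
\[
W(x^+)\le e^{-1/m}\big(W(x)+1\big)\le e^{-1/m}(m+1)\le m ,
\]
which proves the invariance. \qed

\end{document}
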